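\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{{\mathbb R}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\l}{\lambda}

\newcommand{\demo}{\noindent{\it Proof.} }
\newcommand{\findemo}{\qed\bigskip}

\begin{document}

\title[Spectral clusters on Lipschitz surfaces]
{A short proof of sharp $L^p$ bounds on spectral clusters\\
for Lipschitz surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an elementary proof of the $L^p$ bounds of Koch, Smith and Tataru
for spectral clusters of Dirichlet forms with Lipschitz coefficients on a
compact surface. The proof gives the best possible exponent for every
$2\le p\le\infty$, with no logarithmic loss. Its main step is to estimate,
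from above and from below, the integral of the determinant of the
energy-momentum tensor.
\end{abstract}

\maketitle

\section{Introduction}
The aim of this paper is to show that the optimal $L^p$ bounds on spectral
clusters, for a surface with Lipschitz metric, can be obtained by
integration by parts from the conservation of energy and momentum.

Let $M$ be a compact two-dimensional manifold without boundary, and let
$\dv$ be the divergence relative to a fixed smooth volume form. Let $a$ be a
real, symmetric, positive definite form on $T^*(M)$, viewed as a map from
covectors to vectors, and let $\rho$ be a strictly positive function. We
write
$$
Pf=\dv(a\,df)+\l^2\rho\,f\,.
$$
A nonzero solution of $P\phi=0$ is an eigenfunction of frequency $\l$.
By a {\it spectral cluster} of frequency $\l\ge 1$ we mean a function in the
span of the eigenfunctions whose frequencies lie in $[\l-1,\l]$. Set
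$$
\gamma(p)=\tfrac 12-\tfrac 2p\,.
$$

For smooth coefficients, Sogge \cite{So} proved that
$\|f\|_{L^p}\lesssim\l^{\gamma(p)}\|f\|_{L^2}$ for spectral clusters when
$6\le p\le\infty$. For Lipschitz coefficients this is false if $p<8$.
The examples of Grieser \cite{Gr} and Smith--Sogge \cite{SmSo1} show that
the exponent must then be at least $\frac 23(\frac 12-\frac 1p)$. Smith
\cite{Sm} obtained the optimal Lipschitz bounds for $2\le p\le 6$ and for
$p=\infty$. The first improvement on interpolation between these cases is
the main theorem of Koch--Smith--Tataru \cite{KST1}, which states that
\begin{equation}\label{KSTbound}
\|f\|_{L^p(M)}\lesssim
(\log\l)^{p-6}\,\l^{\gamma(p)+\frac 1{3p}2^{(6-p)/2}}\,\|f\|_{L^2(M)}\,,
\qquad p=6,8,10,\ldots
\end{equation}
for $\l\ge 2$. It is proved by induction on $p$, starting from the
dispersive estimates of \cite{Sm} and using a decomposition into tubes at
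each step. In \cite{KST2} the same authors reached the optimal exponents,
with a logarithmic loss for $6<p\le 8$ which equals $(\log\l)^{3/2}$ at
$p=8$. That proof combines wave packets, Strichartz and bilinear estimates,
and a count of bushes of tubes. We prove the following, without using any of
these results.

\begin{theorem}\label{theorem1}
If $a$ and $\rho$ are Lipschitz, then every spectral cluster $f$ of
frequency $\l\ge 1$ satisfies
\begin{equation}\label{sharp}
\|f\|_{L^p(M)}\lesssim
\begin{cases}
\,\l^{\frac 23(\frac 12-\frac 1p)}\,\|f\|_{L^2(M)}\,,\quad & 2\le p\le 8\,,\\
\,\l^{\gamma(p)}\,\|f\|_{L^2(M)}\,, & 8\le p\le\infty\,.
\end{cases}
\end{equation}
\end{theorem}

For $p=6$ both \eqref{KSTbound} and \eqref{sharp} have the factor
$\l^{2/9}$, and for $p\ge 8$ the bound \eqref{sharp} is the stronger one.
Thus Theorem \ref{theorem1} contains \eqref{KSTbound}. It also removes the
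logarithm from the two-dimensional theorem of \cite{KST2}, which to our
knowledge is new. The bounds \eqref{sharp} were known for smooth surfaces
with boundary, whose doubles carry a special type of Lipschitz metric, by
Smith--Sogge \cite{SmSo2}.

The heart of the proof is the estimate
$\|d(|v|^2)\|_{L^2}\lesssim\l$, for a normalized quasimode $v$ whose Fourier
transform is supported in a disc of radius $\eps\l$. It comes from the
energy-momentum tensor $T$ of $v$. The divergence of $T$ involves just one
derivative of the coefficients, and this leads to the bound
$\int\det T\lesssim\l^4$. On the other hand, $\int\det T$ controls
$\l^2\|d(|v|^2)\|_{L^2}^2$, up to errors of size $\l^4$. The fundamental
theorem of calculus then gives the $L^8$ bound.

The model for this argument is the interaction Morawetz inequality for the
Schr\"odinger equation on the line. Its $L^8$ form is due to
Colliander--Holmer--Visan--Zhang \cite{CHVZ}. The form that bounds
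$\partial_x|u|^2$ in $L^2$ is due to Planchon--Vega \cite{PV} and
Colliander--Grillakis--Tzirakis \cite{CGT}, and for free solutions to
Ozawa--Tsutsumi \cite{OT}. Ifrim--Tataru \cite{IT} have used interaction
identities to obtain bilinear bounds for quasilinear flows. Our Lemma
\ref{divcurl} is a version of the div-curl lemma of Zhou, used for bilinear
estimates in \cite{WZ}; determinants of divergence-controlled tensors are
also the subject of Serre's compensated integrability \cite{Se}. The energy
inequality of Lemma \ref{flux} is the one in \cite[Section 2]{KST1}, and the
initial frequency splitting follows \cite{Sm} and \cite{KST1}. What we add
is the application of these ideas to the stationary equation, through the
lower bound of Lemma \ref{lower}.

As in \cite{KST1}, the estimates hold for quasimodes. We say that
coefficients $a$, $\rho$ on $\R^2$ are {\it admissible}, with constant
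$K\ge 1$, if their Lipschitz constants are at most $K$ and
$$
K^{-1}I\le a\le KI\,,\qquad K^{-1}\le\rho\le K\,.
$$
On $\R^2$, implicit constants depend only on $K$ and $p$. Functions may be
complex valued, the pairing $\langle\cdot\,,\cdot\rangle$ is bilinear, and
repeated indices are summed.

\begin{theorem}\label{theorem2}
Let $a$, $\rho$ be admissible and $\l\ge 1$. Suppose that $u\in H^1(\R^2)$
solves $Pu=\dv g_1+g_2$, with $g_1,g_2\in L^2$, and set
$$
E=\|u\|_{L^2}+\l^{-1}\|du\|_{L^2}+\|g_1\|_{L^2}+\l^{-1}\|g_2\|_{L^2}\,.
$$
Then $\|u\|_{L^p}\lesssim\l^{\gamma(p)}E$ for $8\le p<\infty$. The same
holds for $p=\infty$ if $\l^{-2}\|d^2u\|_{L^2}$ is added to $E$.
\end{theorem}

The paper is organized as follows. Section \ref{section:tensor} introduces
the tensor $T$ and proves the energy inequality. Section \ref{section:det}
contains the two bounds on $\int\det T$, and Section \ref{section:proof}
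deduces the $L^8$ estimate from them. In the rest of this section we
localize the problem, first in space and then in frequency.

\medskip

\noindent{\it Theorem \ref{theorem2} implies Theorem \ref{theorem1}.}
Expanding a spectral cluster $f$ in eigenfunctions, which are orthogonal in
$L^2(M,\rho\,dx)$, gives
$$
\|df\|_{L^2}+\|Pf\|_{L^2}\lesssim\l\,\|f\|_{L^2}\,.
$$
Let $u=\psi f$, where $\psi$ belongs to a finite smooth partition of unity
subordinate to coordinate charts. In the chart we absorb the density of the
volume form into $a$ and $\rho$, so that $\dv$ is the Euclidean divergence.
We make the coefficients admissible by patching them to $I$ and $1$ away
from the support of $\psi$. Since
\begin{equation}\label{cutoff}
P(\psi f)=\psi\,Pf+2\langle a\,d\psi,df\rangle+f\dv(a\,d\psi)\,,
\end{equation}
Theorem \ref{theorem2} applies with $g_1=0$ and $E\lesssim\|f\|_{L^2}$.
This gives \eqref{sharp} for $8\le p<\infty$, and H\"older's inequality
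between $L^2$ and $L^8$ gives the range $2\le p\le 8$. For $p=\infty$, which
is not needed for \eqref{KSTbound}, we also use interior $H^2$ regularity
for Lipschitz coefficients \cite[Theorem 8.8]{GT}, in the form
$$
\|d^2u\|_{L^2}\lesssim\|\dv(a\,du)\|_{L^2}+\|u\|_{H^1}
\lesssim\l^2\|f\|_{L^2}\,.
$$

\medskip

Theorem \ref{theorem2} also contains the local estimates produced by the
induction in \cite{KST1}, now without logarithms and on cubes of any
sidelength $r\in[\l^{-1},1]$. Indeed, if $Q$ is such a cube and
$Pf=\dv g_1+g_2$ on its double $Q^*$, then for $8\le p<\infty$
\begin{multline*}
\|f\|_{L^p(Q)}\lesssim\l^{\gamma(p)}\Bigl(\,
r^{-\frac 12}\|f\|_{L^2(Q^*)}+\l^{-1}r^{-\frac 12}\|df\|_{L^2(Q^*)}\\
+r^{\frac 12}\|g_1\|_{L^2(Q^*)}+\l^{-1}r^{\frac 12}\|g_2\|_{L^2(Q^*)}
\Bigr)\,.
\end{multline*}
For $r=1$ this follows from \eqref{cutoff} and
$\psi\dv g_1=\dv(\psi g_1)-\langle g_1,d\psi\rangle$. The general case
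follows by dilating $Q$ to unit size, which preserves admissibility and
replaces $\l$ by $r\l$.

\medskip

\noindent{\it Frequency localization.}
Let $u$ be as in Theorem \ref{theorem2}, and let $S=\chi(D/\l)$ with
$\chi\in C_c^\infty(\R^2)$. We claim that, with constants depending also
on $\chi$,
\begin{equation}\label{localize}
\|Su\|_{L^2}+\l^{-1}\|dSu\|_{L^2}+\l^{-1}\|PSu\|_{L^2}\lesssim E\,.
\end{equation}
Only the last term needs proof. If $b$ is Lipschitz, then $[b,S]$ has kernel
$(b(x)-b(y))\,\l^2k(\l(x-y))$ with $k$ a Schwartz function, so by Young's
inequality its norm on $L^2$ is $O(\l^{-1})$. Since $\l^{-1}\partial_iS$ is
a multiplier of the same type as $S$, it follows that
$$
\partial_i\circ[b,S]=(\partial_ib)\,S+[b,\partial_iS]
$$
has norm $O(1)$. Each term on the right of
$$
PSu=S(\dv g_1+g_2)+\dv\bigl([a,S]\,du\bigr)+\l^2[\rho,S]\,u
$$
therefore has $L^2$ norm $\lesssim\l E$, which proves \eqref{localize}.

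Now take $\chi=1$ on $\{|\xi|\le 2K\}$, and let $w=u-Su$. Then
$\l\|w\|_{L^2}\le(2K)^{-1}\|dw\|_{L^2}$, and $Pw=\dv g_1+g_2-PSu$. Pairing
this equation with $\bar w$ gives
\begin{align*}
\tfrac 3{4K}\,\|dw\|_{L^2}^2
&\le\int\bigl(\langle a\,dw,d\bar w\rangle-\l^2\rho\,|w|^2\bigr)\,dx\\
&\le\|g_1\|_{L^2}\|dw\|_{L^2}+\|g_2-PSu\|_{L^2}\|w\|_{L^2}
\lesssim E\,\|dw\|_{L^2}\,.
\end{align*}
Hence $\l\|w\|_{L^2}+\|dw\|_{L^2}\lesssim E$, and the Sobolev inequality
gives $\|w\|_{L^p}\lesssim E$ for $2\le p<\infty$. For $p=\infty$, with the
enlarged $E$, we have
$\|w\|_{L^\infty}\lesssim\|w\|_{L^2}^{1/2}\|d^2w\|_{L^2}^{1/2}
\lesssim\l^{1/2}E$.

It remains to bound $Su$. Set
$$
\eps=\frac 1{4K^2}\,,
$$
and write $\chi$ as a finite sum of smooth functions, each supported in a
disc of radius $\eps$. The corresponding pieces of $Su$ all satisfy
\eqref{localize}. For each piece we may rotate coordinates so that the
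center of the disc is on the $\xi_1$ axis. Theorem \ref{theorem2} is thus a
consequence of the following.

\begin{theorem}\label{theorem3}
Let $a$, $\rho$ be admissible and $\l\ge 1$. Suppose that $\hat v$ is
supported in a disc of radius $\eps\l$ centered on the $\xi_1$ axis, and
that
\begin{equation}\label{normalize}
\|v\|_{L^2}+\l^{-1}\|dv\|_{L^2}+\l^{-1}\|Pv\|_{L^2}\le 1\,.
\end{equation}
Then $\|v\|_{L^p}\lesssim\l^{\gamma(p)}$ for $8\le p\le\infty$.
\end{theorem}

\section{The energy-momentum tensor}\label{section:tensor}
From now on $v$ is as in Theorem \ref{theorem3}. Define the real quantities
$$
m=|v|^2\,,\qquad
L=\l^2\rho\,m-\langle a\,dv,d\bar v\rangle\,,\qquad
T^i_j=2\re\bigl(a^{ik}\,\partial_kv\,\partial_j\bar v\bigr)+\delta^i_j\,L\,.
$$
Since $\hat v$ has compact support, $v$ is smooth and all of its derivatives
lie in $L^2\cap L^\infty$. The entries of $T$ are therefore Lipschitz and
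belong to $W^{1,1}(\R^2)$, which justifies the integrations by parts below.

Let $T_j$ be the vector field $(T^1_j,T^2_j)$. When we compute
$\partial_iT^i_j$, the two terms
$\pm 2\re(a^{ik}\,\partial_kv\,\partial_i\partial_j\bar v)$ cancel, and we
are left with
$$
\dv T_j=2\re\bigl(Pv\,\partial_j\bar v\bigr)+\l^2(\partial_j\rho)\,m
-\langle(\partial_ja)\,dv,d\bar v\rangle\,.
$$
By \eqref{normalize} and the Cauchy--Schwarz inequality,
\begin{equation}\label{divT}
\|\dv T_j\|_{L^1}\lesssim\l^2\,,\qquad j=1,2\,.
\end{equation}

\begin{lemma}\label{flux}
Uniformly in $t\in\R$,
\begin{equation}\label{energy}
\int_{x_1=t}\bigl(\,|dv|^2+\l^2|v|^2\,\bigr)\,dx_2\lesssim\l^2\,.
\end{equation}
Consequently $\|v\|_{L^\infty}\lesssim\l^{1/2}$.
\end{lemma}
\demo
The terms involving $a^{12}$ cancel in $T^1_1$, so that
$$
T^1_1=a^{11}|\partial_1v|^2-a^{22}|\partial_2v|^2+\l^2\rho\,|v|^2\,.
$$
The Fourier transform of $v(t,\cdot)$ is supported in $|\xi_2|\le\eps\l$, so
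$\|\partial_2v(t,\cdot)\|_{L^2}\le\eps\l\,\|v(t,\cdot)\|_{L^2}$. Since
$K\eps^2\le(2K)^{-1}$, the left side of \eqref{energy} is at most a constant
times
$$
\int_{x_1=t}T^1_1\,dx_2=\int_{x_1<t}\dv T_1\,dx\,,
$$
and \eqref{energy} follows from \eqref{divT}. Finally,
$|v(t,x_2)|^2\le 2\,\|v(t,\cdot)\|_{L^2}\|\partial_2v(t,\cdot)\|_{L^2}
\lesssim\l$.
\findemo

\section{Determinant estimates}\label{section:det}
We begin with the upper bound on $\int\det T$, which uses only
\eqref{divT} and \eqref{energy}.

\begin{lemma}\label{divcurl}
If $X$ and $Y$ are vector fields with components in $W^{1,1}(\R^2)$, then
$$
\Bigl|\int(X^1Y^2-X^2Y^1)\,dx\,\Bigr|\le
\|X^1\|_{L^\infty_{x_1}L^1_{x_2}}\|\dv Y\|_{L^1}
+\|Y^1\|_{L^\infty_{x_1}L^1_{x_2}}\|\dv X\|_{L^1}\,.
$$
\end{lemma}
\demo
The space $W^{1,1}(\R^2)$ embeds in $L^2$ and in
$L^\infty_{x_1}L^1_{x_2}$, so by density we may take
$X,Y\in C_c^\infty$. Put
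$$
\Phi(x)=\int_{-\infty}^{x_2}X^1(x_1,s)\,ds\,,\qquad
\Psi(x)=\int_{-\infty}^{x_2}(\dv X)(x_1,s)\,ds\,.
$$
Then $X^1=\partial_2\Phi$ and $X^2=\Psi-\partial_1\Phi$, and hence
$$
\int(X^1Y^2-X^2Y^1)\,dx=\int\bigl(\langle Y,d\Phi\rangle-\Psi\,Y^1\bigr)\,dx
=-\int\bigl(\Phi\dv Y+\Psi\,Y^1\bigr)\,dx\,.
$$
To conclude, note that
$\|\Phi\|_{L^\infty}\le\|X^1\|_{L^\infty_{x_1}L^1_{x_2}}$ and
$\|\Psi\|_{L^1_{x_1}L^\infty_{x_2}}\le\|\dv X\|_{L^1}$.
\findemo

Since $|T^i_j|\lesssim|dv|^2+\l^2|v|^2$, Lemma \ref{flux} gives
$\|T^1_j\|_{L^\infty_{x_1}L^1_{x_2}}\lesssim\l^2$. Taking $X=T_1$ and
$Y=T_2$, and using \eqref{divT}, we obtain
\begin{equation}\label{upper}
\int\det T\,dx\lesssim\l^4\,.
\end{equation}

We turn to the lower bound. Here the point is that, although $v$ may
oscillate at frequency $\l$, the Fourier transform of $m=v\bar v$ is
supported in the small disc $|\xi|\le 2\eps\l$.

\begin{lemma}\label{lower}
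There is a constant $C$, depending only on $K$, such that
$$
\int\det T\,dx\ge\frac{\l^2}{2K^2}\,\|dm\|_{L^2}^2-C\l^4\,.
$$
\end{lemma}
\demo
As a matrix, $T=B+L\,I$, where $B=2aG$ and
$G_{kj}=\re(\partial_kv\,\partial_j\bar v)$. Since $G$ is a Gram matrix,
$\det B\ge 0$. Also
$\tr B=2\langle a\,dv,d\bar v\rangle=2(\l^2\rho\,m-L)$. Therefore,
pointwise,
\begin{equation}\label{pointwise}
\det T=\det B+L\tr B+L^2\ge 2\l^2\rho\,m\,L-L^2\,.
\end{equation}
By the product rule,
\begin{equation}\label{Lformula}
2L=-\dv(a\,dm)+R\,,\qquad R=2\re(\bar v\,Pv)\,.
\end{equation}
The bound $\|v\|_{L^\infty}\lesssim\l^{1/2}$ and \eqref{normalize} give the
crude estimates
\begin{equation}\label{crude}
\|m\|_{L^2}\lesssim\l^{\frac 12}\,,\qquad
\|dm\|_{L^2}+\|R\|_{L^2}\lesssim\l^{\frac 32}\,,
\end{equation}
which suffice for all error terms.

For the first term on the right of \eqref{pointwise}, we insert
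\eqref{Lformula}, integrate by parts, and use \eqref{crude}:
\begin{align*}
2\int\rho\,m\,L\,dx
&=\int\Bigl(\rho\,\langle a\,dm,dm\rangle+m\,\langle a\,dm,d\rho\rangle
+\rho\,m\,R\Bigr)\,dx\\
&\ge K^{-2}\|dm\|_{L^2}^2-C\l^2\,.
\end{align*}
For the second term, the support of $\widehat m$ gives
$\|d^2m\|_{L^2}\le 2\eps\l\,\|dm\|_{L^2}$, where $d^2m$ is measured in the
Hilbert--Schmidt norm. By the choice of $\eps$,
$$
\|a^{ij}\partial_i\partial_jm\|_{L^2}\le\sqrt 2\,K\,\|d^2m\|_{L^2}
\le K^{-1}\l\,\|dm\|_{L^2}\,.
$$
The remaining terms in \eqref{Lformula} are $(\partial_ia^{ij})\partial_jm$
and $R$, and they have $L^2$ norm $O(\l^{3/2})$ by \eqref{crude}. Thus
$2\|L\|_{L^2}\le K^{-1}\l\,\|dm\|_{L^2}+C\l^{3/2}$, and so
$$
\|L\|_{L^2}^2\le\tfrac 12\,K^{-2}\l^2\,\|dm\|_{L^2}^2+C\l^3\,.
$$
Integrating \eqref{pointwise} now proves the lemma.
\findemo

\section{Proof of Theorem \ref{theorem3}}\label{section:proof}
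Comparing \eqref{upper} with Lemma \ref{lower}, we find that
\begin{equation}\label{morawetz}
\|dm\|_{L^2}\lesssim\l\,.
\end{equation}
Fix $t\in\R$. The function $|v(t,\cdot)|^3$ is $C^1$, tends to $0$ at
infinity, and has derivative $\frac 32\,|v|\,\partial_2m$. Hence
$$
\|v(t,\cdot)\|_{L^\infty}^3\le
\tfrac 32\,\|v(t,\cdot)\|_{L^2}\,\|\partial_2m(t,\cdot)\|_{L^2}\,.
$$
By Lemma \ref{flux} we have $\|v(t,\cdot)\|_{L^2}\lesssim 1$, so that
$$
\int_{x_1=t}|v|^8\,dx_2\le\|v(t,\cdot)\|_{L^\infty}^6\,\|v(t,\cdot)\|_{L^2}^2
\lesssim\|\partial_2m(t,\cdot)\|_{L^2}^2\,.
$$
We integrate in $t$ and apply \eqref{morawetz} to obtain
$\|v\|_{L^8}\lesssim\l^{1/4}$. Together with the $L^\infty$ bound of Lemma
\ref{flux}, this gives, for $8\le p\le\infty$,
$$
\|v\|_{L^p}\le\|v\|_{L^8}^{\frac 8p}\,\|v\|_{L^\infty}^{1-\frac 8p}
\lesssim\l^{\frac 12-\frac 2p}\,.
$$
This proves Theorem \ref{theorem3}, and with it Theorems \ref{theorem2} and
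\ref{theorem1}.
\qed

\end{document}
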